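\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\prob}{prob}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Asymptotic behaviour of the paint number\\ of sparse graphs and line graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\chi_P(G)$ be the paint number, or on-line list chromatic number, of a graph $G$. By the Johansson--Molloy theorem, a triangle-free graph of maximum degree $\Delta$ has list chromatic number at most
\[
(1+o(1))\frac{\Delta}{\ln\Delta}.
\]
We prove the same bound for $\chi_P(G)$, and even for the on-line DP-chromatic number. We also prove the on-line versions of Kahn's two theorems on list edge colorings. In particular, the paint index of a multigraph is asymptotically equal to its chromatic index.
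\end{abstract}

\section{Introduction}

The \textit{painting game} of Schauz~\cite{Sch} and Zhu~\cite{Zhu} is played on a finite graph $G$ in which every vertex starts with $k$ tokens. In each round Lister \textit{marks} a non-empty set of unpainted vertices and takes one token from each of them. Painter then \textit{paints} an independent subset of the marked set. Lister wins if a round ends with an unpainted vertex that has no tokens, and Painter wins otherwise. The \textit{paint number} $\chi_P(G)$ is the least $k$ for which Painter has a winning strategy. One may view a marked set as the set of vertices whose lists contain a given color, so $\chi_P(G)$ is at least the list chromatic number $\chi_\ell(G)$.

In the \textit{DP-painting game}~\cite{KKLZ} Lister takes $g(v)\geqslant 0$ tokens from each unpainted vertex $v$, at least one in total. He presents disjoint sets of new colors $L(v)$ with $|L(v)|=g(v)$ and, for every edge $uv$, a matching between $L(u)$ and $L(v)$. Matched colors are said to \textit{conflict}. Painter paints some vertices by colors from their sets, without conflicts. The corresponding least $k$ is denoted by $\chi_{DPP}(G)$. Clearly $\chi_P(G)\leqslant\chi_{DPP}(G)$.

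We study graphs whose maximum degree $\Delta$ is large and whose number of vertices is arbitrary. The problem is whether the main bounds for list colorings obtained by the Lov\'asz local lemma remain true on-line.

\subsection{Upper bounds}

Johansson~\cite{Joh} proved that $\chi_\ell(G)=O(\Delta/\ln\Delta)$ for triangle-free graphs. Molloy~\cite{Mol} improved this to
\[
\chi_\ell(G)\leqslant(1+o(1))\frac{\Delta}{\ln\Delta},
\]
and Bernshteyn~\cite{Ber2} extended the result to DP-colorings. For $K_r$-free graphs, $r$ fixed, the papers~\cite{Mol,Ber2} also prove Johansson's bound $O(\Delta\ln\ln\Delta/\ln\Delta)$. These proofs need all the lists in advance.

Much less was available for the games. Zhu's bound $\chi_P(G)\leqslant\chi(G)\ln|V(G)|+1$~\cite{Zhu} depends on the number of vertices. Brooks' theorem holds on-line~\cite{HKS}. For graphs of fixed chromatic number $r$, Bradshaw and Zeng~\cite{BZ} obtained
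\[
\chi_P(G)\leqslant\Bigl(1-\frac1{4r+1}\Bigr)\Delta+2,\qquad \chi_{DPP}(G)\leqslant\Delta-\Omega\bigl(\sqrt{\Delta\ln\Delta}\bigr).
\]
As far as we know, no bound $o(\Delta)$ has been proved for the class of triangle-free graphs in either game. We show that Molloy's bound holds in both.

\subsection{Lower bounds}

An off-line bound does not automatically give an on-line one: the difference $\chi_P-\chi_\ell$ is unbounded already for complete bipartite graphs~\cite{DGK}.

There are triangle-free graphs with chromatic number at least
\[
\Bigl(\frac12-o(1)\Bigr)\frac{\Delta}{\ln\Delta},
\]
see~\cite{Bol}. The same lower bound holds for the DP-chromatic number, and hence for $\chi_{DPP}$, of every $\Delta$-regular graph~\cite{Ber1}. Thus our result determines $\chi_{DPP}$ of every regular triangle-free graph up to a factor $2+o(1)$.

\subsection{Edge colorings}

The \textit{paint index} $\chi'_P(H)$ of a loopless multigraph or a hypergraph $H$ is the paint number of its line graph. The on-line form of the list edge coloring conjecture says that $\chi'_P(H)$ equals the chromatic index $\chi'(H)$ for every multigraph. The kernel method proves this in the bipartite case and gives $\chi'_P(H)\leqslant 3\Delta/2$ in general~\cite{Sch}.

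Kahn proved that the list chromatic index is $(1+o(1))\chi'(H)$ for multigraphs~\cite{Kahn2}, and $(1+o(1))\Delta$ for hypergraphs of fixed uniformity with codegrees $o(\Delta)$~\cite{Kahn1}. We prove both statements for $\chi'_P$.

\subsection{Random parts}

Our strategies loosely resemble the argument of Cherkashin and Petrov~\cite{CP} for list colorings of hypergraphs. They cut a hypergraph into sparse parts by random auxiliary colors. Then they send each color of the lists to a random part, with probability proportional to the needs of that part. An exponential tail estimate and a union bound finish this step.

The random trial for one color uses nothing about the other colors, so Painter can perform it when the color arrives. We also use a new random trial in every round. The obstacle is the union bound, which depends on the size of the graph. The usual local lemma cannot replace it, since Lister sees the earlier outcomes before he moves. The main new tool is Lemma~\ref{main}, a local lemma that can be applied any number of times with no loss.

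\paragraph{Structure of the paper.} In Section 2 we prove this lemma and the bounds for triangle-free and $K_r$-free graphs. Section 3 deals with the paint index. Section 4 lists some problems that remain.

\section{Vertex colorings}

Let $\Gamma$ be a graph on a finite set $V$, and let $\Gamma[v]$ consist of $v$ and its neighbors. For $x\in\mathbb{R}_{\geqslant0}^V$ and $U\subset V$ put
\[
Z_U=Z_U(x)=\sum_{J\subset U\text{ independent}}(-1)^{|J|}\prod_{v\in J}x_v .
\]
Then $Z_\emptyset=1$ and
\begin{equation}\label{rec}
Z_U=Z_{U-v}-x_vZ_{U\setminus\Gamma[v]}\qquad\text{for }v\in U.
\end{equation}
Call $x$ \textit{safe on $U$} if $Z_W(x)>0$ for all $W\subset U$, and \textit{safe} if it is safe on $V$. This is Shearer's condition~\cite{She1,SS}.

All coordinates of a safe vector are less than $1$. In the other direction, if the degrees of $\Gamma$ are at most $D$, where $D\geqslant1$, then
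\begin{equation}\label{start}
\max_v x_v\leqslant\frac1{e(D+1)}\quad\Longrightarrow\quad x\text{ is safe}.
\end{equation}
Indeed, one gets $Z_U\geqslant\frac D{D+1}Z_{U-v}>0$ from \eqref{rec} by induction on $|U|$, since the induction hypothesis gives $Z_{U\setminus\Gamma[v]}\leqslant(1+1/D)^DZ_{U-v}$.

Both sections rest on the next statement.

\begin{lemma}\label{main}
Let $x$ be safe. Let $X$ be a random vector taking finitely many values in $\mathbb{R}_{\geqslant0}^V$, such that
\begin{equation}\label{cond}
\E\bigl(X_v\mid X_u,\ u\notin\Gamma[v]\bigr)\leqslant x_v\qquad\text{for all }v\in V.
\end{equation}
Then $X$ is safe with positive probability.
\end{lemma}

For indicators of events this is Shearer's local lemma, because the only safe vector in $\{0,1\}^V$ is zero. The point of the general form is that its conclusion is again its hypothesis. A related use of $Z_V$, as a potential for fixing independent variables one by one, appears in~\cite{HSV}.

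The proof uses twice the following comparison, which is essentially Shearer's argument.

\begin{proposition}\label{compare}
Let $v\in U$, and let $x$ be safe on $U-v$. Suppose that real numbers $Y_T$, $T\subset U$, satisfy $Y_\emptyset=1$ and
\begin{equation}\label{ineq}
Y_T\geqslant Y_{T-u}-x_uY_{T\setminus\Gamma[u]}
\end{equation}
whenever $u\in T\subset U-v$, and also for $(T,u)=(U,v)$. Then $Y_{U-v}>0$ and $Y_U/Y_{U-v}\geqslant Z_U/Z_{U-v}$.
\end{proposition}

\begin{proof}
We use induction on $|U|$. Every pair $(T,u)$ with $u\in T\subset U-v$ satisfies the assumptions, so $Y_{T-u}>0$ and $Y_T/Y_{T-u}\geqslant Z_T/Z_{T-u}>0$. In particular, $Y_T>0$ for all $T\subset U-v$. Remove the neighbors of $v$ from $U-v$ one at a time and multiply these inequalities. This gives $Y_{U-v}/Y_{U\setminus\Gamma[v]}\geqslant Z_{U-v}/Z_{U\setminus\Gamma[v]}$, whence
\[
\frac{Y_U}{Y_{U-v}}\geqslant1-x_v\frac{Y_{U\setminus\Gamma[v]}}{Y_{U-v}}\geqslant1-x_v\frac{Z_{U\setminus\Gamma[v]}}{Z_{U-v}}=\frac{Z_U}{Z_{U-v}}.\qedhere
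\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}]
For $y\in\mathbb{R}_{\geqslant0}^V$ put $F_U(y)=Z_U(y)$ if $y$ is safe on $U$, and $F_U(y)=0$ otherwise. We claim that
\begin{equation}\label{trunc}
F_U(y)\geqslant F_{U-v}(y)-y_vF_{U\setminus\Gamma[v]}(y)\qquad\text{for }v\in U.
\end{equation}
If $y$ is not safe on $U-v$, the right hand side is non-positive and we are done. Otherwise the right hand side equals $Z_U(y)$, and it suffices to show that $Z_U(y)>0$ makes $y$ safe on $U$.

So let $v\in W\subset U$. Apply Proposition~\ref{compare} to the vector $y$ and the numbers $Y_T=Z_{T\cap W}(y)$. For $u\in W$, in particular for $u=v$, inequality \eqref{ineq} is an equality by \eqref{rec}. For $u\notin W$ and $T\subset U-v$ it holds because $Y_T=Y_{T-u}$ and $Y_{T\setminus\Gamma[u]}>0$. We obtain $Z_W(y)/Z_{W-v}(y)\geqslant Z_U(y)/Z_{U-v}(y)>0$. Thus $Z_W(y)>0$, and \eqref{trunc} is proved.

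Now put $Y_U=\E F_U(X)$. The random variable $F_{U\setminus\Gamma[v]}(X)$ is non-negative and depends only on $X_u$, $u\notin\Gamma[v]$. So \eqref{cond} and \eqref{trunc} give
\[
Y_U\geqslant Y_{U-v}-x_vY_{U\setminus\Gamma[v]}\qquad\text{for all }v\in U\subset V.
\]
Since $x$ is safe, Proposition~\ref{compare} yields $Y_V>0$. Hence $F_V(X)>0$ with positive probability.
\end{proof}

We turn to the games. Until the end of the section $G$ has maximum degree at most $\Delta$, the number $\Delta$ is sufficiently large, $N[v]$ is the closed neighborhood of $v$ in $G$, and
\[
\ell=\ln\Delta,\qquad\theta=\ell^2/\Delta .
\]
In the painting game we put $g(v)=1$ for marked vertices and $g(v)=0$ for the others.

Consider a random answer of Painter to a move of Lister. Let $n_v$ be the number of neighbors of $v$ painted in this round, and let $B_v$ be the event that $v$ stays unpainted. Call the answer \textit{$\sigma$-good} if for every currently unpainted vertex $v$
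\begin{equation}\label{good}
\E\bigl(e^{-\theta n_v}\mathbf 1_{B_v}\mid\mathcal F_v\bigr)\leqslant e^{-\theta\sigma g(v)},
\end{equation}
where $\mathcal F_v$ records which vertices at distance at least $4$ from $v$ get painted. Informally, each token buys either $\sigma$ painted neighbors or a fair chance to be painted. A linear version of this alternative is familiar from fractional colorings~\cite[Chapter 21]{MR}. Note that \eqref{good} is trivial for $g(v)=0$.

\begin{lemma}\label{win}
Let $\sigma>0$ and $k=\lceil(1+6/\ell)\Delta/\sigma\rceil$. If in the game with $k$ tokens every move of Lister has a $\sigma$-good answer, then Painter has a winning strategy.
\end{lemma}

\begin{proof}
Join two vertices in $\Gamma$ if their distance in $G$ is between $1$ and $4$. The degrees of $\Gamma$ are at most $\Delta^4$. For an unpainted vertex $v$ with $t_v$ tokens and $d_v$ unpainted neighbors put
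\[
x_v=\exp\bigl(\theta(d_v-\sigma t_v)\bigr),
\]
and for a painted vertex put $x_v=0$. At the start $x_v\leqslant e^{-6\theta\Delta/\ell}=\Delta^{-6}$, so $x$ is safe by \eqref{start}.

Suppose that $x$ is safe before a round, and let $X$ be the vector after a $\sigma$-good answer. If $v$ was already painted, then $X_v=0$. Otherwise $X_v=x_ve^{\theta\sigma g(v)}e^{-\theta n_v}\mathbf 1_{B_v}$. All $X_u$ with $u\notin\Gamma[v]$ are determined by $\mathcal F_v$, so \eqref{good} implies \eqref{cond}. By Lemma~\ref{main} some outcome of the answer gives a safe vector, and Painter plays this outcome.

Thus $x$ stays safe throughout the game. An unpainted vertex without tokens would have $x_v\geqslant1$, so there is never such a vertex.
\end{proof}

It remains to find good answers. The first step below is a version of Molloy's random partial coloring~\cite{Mol,Ber2}.

\begin{lemma}\label{trianglefree}
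Let $G$ be triangle-free and $\sigma=\ell-8\ln\ell$. In the DP-painting game with $k=\lceil(1+6/\ell)\Delta/\sigma\rceil$ tokens every move has a $\sigma$-good answer.
\end{lemma}

\begin{proof}
Put $p=\lceil\ell\rceil$ and $R=\lceil\ell^4\rceil$. The answer consists of two steps.

First, add to each set $L(v)$ another $p$ auxiliary colors, which conflict with nothing. Choose one color for every unpainted vertex, uniformly among all choices without conflicts. A vertex that gets an auxiliary color is \textit{blank}. All the others are painted.

Call a non-auxiliary color \textit{free} if it belongs to a blank vertex and conflicts with no chosen color. In the second step, activate all non-auxiliary colors independently with probability $1/R$. Paint a blank vertex if it has a free activated color that conflicts with no free activated color. This is a legal answer.

Fix an unpainted vertex $v$ with $g=g(v)\geqslant1$. Condition on the first step choices and on the activations at all vertices outside $N[v]$. The fate of a vertex depends only on the choices and activations within distance $2$ from it, so $\mathcal F_v$ is now determined. Since $B_v$ can occur only for blank $v$, we may also condition on $v$ being blank; this can only increase the expectation in \eqref{good}.

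For an unpainted neighbor $u$ of $v$, let $A_u$ be the set of its non-auxiliary colors that conflict with no color chosen outside $N[v]$. There are no edges between the neighbors of $v$. Hence they make independent uniform choices, each among $A_u$ and its $p$ auxiliary colors. Let $m\leqslant n_v$ be the number of neighbors painted in the first step. Then
\begin{equation}\label{tilt}
\E\bigl(e^{-\theta n_v}\mathbf 1_{B_v}\bigr)\leqslant\E e^{-\theta m}\cdot\prob^*(B_v),
\end{equation}
where $\prob^*$ is the measure with density proportional to $e^{-\theta m}$. Under $\prob^*$ the choices and the activations are still independent, and the law of the activations is unchanged. The vertex $u$ picks each color of $A_u$ with probability
\[
\pi_u=\frac1{pe^\theta+|A_u|},
\]
and it is blank with probability $pe^\theta\pi_u$.

Below $c$ runs over the $g$ non-auxiliary colors of $v$. Let $U_c$ be the set of neighbors $u$ for which $c$ conflicts with a color of $A_u$, and put $s_c=\sum_{u\in U_c}\pi_u$. A vertex $u$ lies in at most $|A_u|$ of the sets $U_c$. Using $1+(e^\theta-1)y\geqslant e^{\theta y}$ for $y\in[0,1]$, we get
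\begin{equation}\label{first}
\E e^{-\theta m}=\prod_u\frac1{1+(e^\theta-1)|A_u|\pi_u}\leqslant\exp\Bigl(-\theta\sum_u|A_u|\pi_u\Bigr)\leqslant\prod_ce^{-\theta s_c}.
\end{equation}

Next we estimate $\prob^*(B_v)$. For $u\in U_c$ we have $\pi_u\leqslant1/(p+1)$, therefore
\[
\prob^*(c\text{ is free})=\prod_{u\in U_c}(1-\pi_u)\geqslant e^{-(1+1/p)s_c}.
\]
Let $b_c$ be the number of blank vertices in $U_c$. It equals the number of free colors conflicting with $c$. Call $c$ \textit{crowded} if it is free and $b_c>R$. For $z=1+1/(2p)$ we have
\[
\E^*\bigl(z^{b_c}\mathbf 1_{c\text{ is free}}\bigr)=\prod_{u\in U_c}\bigl(1-\pi_u+(z-1)pe^\theta\pi_u\bigr)\leqslant1,
\]
as $e^\theta\leqslant2$. So a crowded color exists with probability at most $kz^{-R}\leqslant e^{-\ell^3/4}$.

Suppose that $v$ has $f$ free colors and none is crowded. Each of them succeeds in the second step with probability at least $\frac1R(1-\frac1R)^R\geqslant\frac1{4R}$. These successes are independent, because no color conflicts with two colors of $v$. Hence
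\[
\prob^*(B_v)\leqslant\E^*\Bigl(1-\frac1{4R}\Bigr)^{f}+e^{-\ell^3/4}.
\]
The neighbors act independently, and each of them blocks at most one color of $v$. By negative association for balls and bins~\cite{DR}, the probability that all colors of a given set are blocked is at most the product of the individual probabilities. Expanding the product $\prod_c\bigl(1-\frac1{4R}+\frac1{4R}\mathbf 1_{c\text{ is blocked}}\bigr)$, we obtain
\begin{equation}\label{second}
\prob^*(B_v)\leqslant\prod_c\exp\Bigl(-\frac{e^{-(1+1/p)s_c}}{4R}\Bigr)+e^{-\ell^3/4}.
\end{equation}

Finally, for all $s\geqslant0$,
\[
\theta s+\frac{e^{-(1+1/p)s}}{4R}\geqslant\theta(\sigma+1).
\]
This is clear for $s\geqslant\sigma+1$. For smaller $s$ we have $(1+1/p)s\leqslant\sigma+2$, and the second summand is at least $\ell^8/(4e^2R\Delta)\geqslant\ell^3/\Delta\geqslant\theta(\sigma+1)$.

Since $\theta\sigma g\leqslant\theta\sigma k\leqslant2\ell^2$, the estimates \eqref{tilt}, \eqref{first} and \eqref{second} give
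\[
\E\bigl(e^{-\theta n_v}\mathbf 1_{B_v}\bigr)\leqslant e^{-\theta(\sigma+1)g}+e^{-\ell^3/4}\leqslant e^{-\theta\sigma g}\bigl(e^{-\theta}+e^{2\ell^2-\ell^3/4}\bigr)\leqslant e^{-\theta\sigma g}.\qedhere
\]
\end{proof}

Lemmas~\ref{win} and~\ref{trianglefree} together prove the on-line Johansson--Molloy theorem.

\begin{theorem}\label{JM}
For all sufficiently large $\Delta$, every triangle-free graph $G$ of maximum degree at most $\Delta$ satisfies
\[
\chi_P(G)\leqslant\chi_{DPP}(G)\leqslant\frac{\Delta}{\ln\Delta-9\ln\ln\Delta}.
\]
\end{theorem}

For larger forbidden cliques we combine Lemma~\ref{win} with a counting argument of Shearer~\cite{She2}, which is also used in~\cite{Mol}.

\begin{theorem}\label{Kr}
For fixed $r\geqslant4$ and sufficiently large $\Delta$, every $K_r$-free graph $G$ of maximum degree at most $\Delta$ satisfies $\chi_P(G)\leqslant6r\Delta\ln\ln\Delta/\ln\Delta$.
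\end{theorem}

\begin{proof}
Put $s=\ell/(4r\ln\ell)$ and $\sigma=4s/5$. By Lemma~\ref{win} it suffices to check that a uniformly random independent subset $I$ of the marked set is a $\sigma$-good answer.

Fix a marked vertex $v$ and condition on $I\setminus N[v]$. Let $G_v$ be the graph induced by the marked neighbors of $v$ that have no neighbor in $I\setminus N[v]$. Let $M$ be the number of independent sets of $G_v$, including the empty one. Then $I\cap N[v]$ is uniformly distributed among these $M$ sets and $\{v\}$.

If $M\leqslant\sqrt\Delta$, the expectation in \eqref{good} is at most $1-1/(M+1)\leqslant1-\theta\sigma\leqslant e^{-\theta\sigma}$.

Let $M>\sqrt\Delta$. The independence number of $G_v$ is at most $\log_2M$, so the Erd\H os--Szekeres bound for Ramsey numbers gives $|V(G_v)|+1\leqslant(1+\log_2M)^r\leqslant(2\ln M)^r$. Hence at most $(2\ln M)^{rs}$ independent sets have size at most $s$. This number does not exceed $\sqrt M$, because $2\ln M\geqslant\ell$ and $(\ln y)/y$ decreases for $y\geqslant e$. So the expectation in \eqref{good} is at most
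\[
1-(1-\Delta^{-1/4})(1-e^{-\theta s})\leqslant1-\theta\sigma\leqslant e^{-\theta\sigma}.\qedhere
\]
\end{proof}

\section{Edge colorings}

In this section the tokens lie on edges and Painter paints matchings. Repeated edges are allowed, and distances between edges are measured in the line graph.

\begin{theorem}\label{edges}
\begin{enumerate}[(a)]
\item For loopless multigraphs, $\chi'_P(H)=(1+o(1))\chi'(H)$ as $\chi'(H)\to\infty$.
\item For every $n\geqslant2$ and $\delta>0$ there is $\gamma>0$ with the following property. If in an $n$-uniform hypergraph $H$ every vertex lies in at most $\Delta$ edges and every pair of vertices lies in at most $\gamma\Delta$ edges, then $\chi'_P(H)\leqslant(1+\delta)\Delta$.
\end{enumerate}
\end{theorem}

We treat both cases together. Fix $\varepsilon\in(0,1/10)$ and put $b=\lceil1/\varepsilon\rceil$. In case (a) put $n=2$ and $k=\chi'(H)$. In case (b) put $k=\Delta$ and take $\gamma$ small in terms of $n$ and $\varepsilon$. We may assume that $k$ is large in terms of $n$ and $\varepsilon$; in case (b) this follows from $\gamma\Delta\geqslant1$, which holds as soon as $H$ has an edge.

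We call certain non-empty sets of edges \textit{constraints}, and give each constraint $Q$ a \textit{capacity} $c(Q)$. The set of edges through a vertex is a constraint of capacity $1$. In case (a) there are further constraints. Namely, for every connected vertex set $S$ of odd size with $3\leqslant|S|\leqslant b$, the set $E(S)$ of edges inside $S$ is a constraint of capacity $(|S|-1)/2$. In both cases a matching has at most $c(Q)$ edges in $Q$, and $|Q|\leqslant c(Q)k$.

For weights $q_e$ on the edges we write $q(Q)=\sum_{e\in Q}q_e$. The weights are \textit{admissible} if
\[
0\leqslant q_e\leqslant\frac2{\varepsilon k}\quad\text{for all }e,\qquad q(Q)\leqslant(1-\varepsilon)c(Q)\quad\text{for all }Q.
\]

For multigraphs we rely on two known results. Let $\mathcal P(H)$ be the convex hull of the indicator vectors of matchings. By Edmonds' theorem~\cite{Edm}, a non-negative vector $y$ lies in $\mathcal P(H)$ if and only if its sum at every vertex is at most $1$ and $y(E(S))\leqslant(|S|-1)/2$ for every odd set $S$. The second result is due to Kahn and Kayll~\cite{KK}; see also~\cite{Kahn2}.

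\begin{proposition}\label{hardcore}
For every $\eta\in(0,1)$ there is $\rho$ such that the following holds. For every multigraph $H$ and every $y\in(1-\eta)\mathcal P(H)$ there is a random matching $I$ with
\[
\prob(e\in I)=y_e\qquad\text{and}\qquad\prob(e\in I\mid A)\geqslant(1-\eta)y_e
\]
for every edge $e$ and every event $A$ of positive probability determined by the restriction of $I$ to the edges at distance more than $\rho$ from $e$.
\end{proposition}

Here $I$ has the hard-core distribution with marginals $y$.

\begin{lemma}\label{sampler}
There is $\rho=\rho(n,\varepsilon)$ such that for all admissible weights $q$ there is a random matching $I\subset\{e:q_e>0\}$ with
\[
\prob(e\in I\mid A)\geqslant q_e
\]
for every edge $e$ and every event $A$ of positive probability determined by the restriction of $I$ to the edges at distance more than $\rho$ from $e$.
\end{lemma}

\begin{proof}
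\textit{Case (a).} If $|S|>b$, the constraints at the vertices give
\[
q(E(S))\leqslant(1-\varepsilon)\frac{|S|}2\leqslant(1-\varepsilon^2)\frac{|S|-1}2.
\]
For a smaller odd set $S$ we get $q(E(S))\leqslant(1-\varepsilon)(|S|-1)/2$ by summing over its components, at least one of which is odd. Thus $q\in(1-\varepsilon^2)\mathcal P(H)$. Apply Proposition~\ref{hardcore} with $\eta=\varepsilon^2/2$ and $y=q/(1-\eta)$.

\textit{Case (b).} We take a bounded number of sparse random parts of $H$ and build the matching from them in turn. This is a local form of the R\"odl nibble, close to Spencer's argument~\cite{Spe}.

Put $y_e=(1+\varepsilon)q_e$. The sum of $y$ over the edges through a vertex is at most $1-\varepsilon^2$, and over the edges through a pair of vertices it is at most $4\gamma/\varepsilon$. Let $C=2\varepsilon^{-2n}$ and $T=\lceil2nC/\varepsilon\rceil$.

We define random matchings $\emptyset=I_0\subset I_1\subset\dots\subset I_T$. Let $\varphi_{e,j}$ be the probability that $e$ is disjoint from all edges of $I_{j-1}$. The part $E_j$ contains each edge $e$ with probability $y_e/(T\varphi_{e,j})$, independently of everything else. To get $I_j$, add to $I_{j-1}$ those edges of $E_j$ that meet neither an edge of $I_{j-1}$ nor another edge of $E_j$.

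We show by induction on $j$ that $\varphi_{e,j}\geqslant1/C$ for all $e$; in particular, the parts are well defined. This is clear for $j=1$. Suppose that it holds up to $j$. Then $\prob(f\in E_i)\leqslant Cy_f/T$ for all $f$ and all $i\leqslant j$, and so
\begin{equation}\label{step}
\Bigl(1-\frac{nC}T\Bigr)\frac{y_e}T\leqslant\prob(e\in I_i\setminus I_{i-1})\leqslant\frac{y_e}T\qquad(i\leqslant j).
\end{equation}
Hence each vertex is left uncovered by $I_j$ with probability at least $\varepsilon^2$. For $j<T$ we now check that these events are almost independent for the $n$ vertices of an edge $e$.

Call an edge \textit{chosen} if it lies in $E_1\cup\dots\cup E_j$. Consider the following search from a vertex $v$. At first only $v$ is reached. At each of $T$ stages, reveal for every edge through a reached vertex which parts contain it, and declare the vertices of the chosen ones reached. By induction on $i$, the membership of a chosen edge in $I_i$ depends only on the data within distance $i$ from it in the line graph of the chosen edges. So the search decides whether $I_j$ covers $v$.

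Run the searches from the $n$ vertices of $e$ one after another, on $n$ independent copies of $(E_1,\dots,E_j)$. With probability at least $\varepsilon^{2n}=2/C$ they all find their vertex uncovered. Glue the copies into one sample: an edge takes its data from the first search that reveals it, and gets fresh data if no search does. Every value is unread at the moment when it is assigned, so the glued sample has the right distribution.

Each search runs on the glued sample as it did on its own copy, unless some edge is revealed by two searches and is chosen in one of their two copies. In that case two vertices of $e$ are joined by a path of at most $2T$ distinct edges, each chosen in some copy. An edge $f$ is chosen in some copy with probability at most $nCy_f$, independently of the other edges. For fixed ends, the expected number of such paths of length $m$ is at most $(n^2C)^m\cdot4\gamma/\varepsilon$, since the last edge must contain two prescribed vertices. So the exceptional event has probability at most
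\[
n^2\cdot2T(n^2C)^{2T}\cdot4\gamma/\varepsilon\leqslant1/C
\]
for small $\gamma$. Thus $\varphi_{e,j+1}\geqslant1/C$, and the induction is complete.

Put $I=I_T$. By \eqref{step}, $\prob(e\in I)\geqslant(1-\varepsilon/2)y_e\geqslant q_e$. The event $e\in I$ depends only on the independent data of the edges within distance $T$ from $e$. So for $\rho=2T$ it is independent of $A$.
\end{proof}

Now we describe Painter's strategy. It offers each color to an edge with probability roughly inverse to the number of tokens that this edge has left.

\begin{lemma}\label{strategy}
Let $K=\lceil k/(1-3\varepsilon)\rceil$ and $K_0=\lceil\varepsilon k\rceil$. Then $\chi'_P(H)\leqslant K+nK_0$.
\end{lemma}

\begin{proof}
Painter keeps for every edge $e$ a counter $t_e$, initially equal to $K$, and a weight $w_e=1/t_e$. When the counter reaches $K_0$, the edge becomes \textit{urgent}. An urgent edge keeps the weight $1/K_0$ forever, even after it is painted. An edge painted before it becomes urgent gets weight $0$.

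Put $\beta=\sqrt k$, and for every constraint $Q$ put
\[
x_Q=\exp\Bigl(\beta\bigl(w(Q)-(1-2\varepsilon)c(Q)\bigr)\Bigr).
\]
Join two different constraints in $\Gamma$ if they contain edges at distance at most $\rho$, with $\rho$ from Lemma~\ref{sampler}. The degrees of $H$ are at most $k$, so the degrees of $\Gamma$ are bounded by a polynomial in $k$ that depends only on $n$ and $\varepsilon$. Initially $w(Q)\leqslant(1-3\varepsilon)c(Q)$, so $x_Q\leqslant e^{-\varepsilon\sqrt k}$, and $x$ is safe by \eqref{start}.

Suppose that $x$ is safe before a round. In particular, $w(Q)<(1-2\varepsilon)c(Q)$ for all $Q$. Painter first paints a maximal matching of marked urgent edges. Call the other marked edges \textit{blocked} if they meet this matching, and \textit{active} otherwise. By maximality, no active edge is urgent.

Put $q_e=(1+\varepsilon)/t_e$ for active edges and $q_e=0$ for the rest. These weights are admissible. Take the random matching $I$ from Lemma~\ref{sampler}, paint it, and decrease by one the counters of the remaining active edges. Let $X$ be the resulting vector.

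Fix a constraint $Q$. We have $X_Q=x_Qe^{\beta(a-\xi)}$, where
\[
a=\sum_{e\in Q\text{ active}}\frac1{t_e(t_e-1)},\qquad\xi=\sum_{e\in Q\cap I}\frac1{t_e-1}.
\]
Let $\mathcal F$ record the restriction of $I$ to the edges at distance more than $\rho$ from all edges of $Q$. It determines $X_{Q'}$ for every $Q'\notin\Gamma[Q]$. By Lemma~\ref{sampler}, $\E(\xi\mid\mathcal F)\geqslant(1+\varepsilon)a$. Also $\beta\xi\leqslant\beta b/K_0\leqslant\varepsilon$, so
\[
e^{-\beta\xi}\leqslant1-\frac{\beta\xi}{1+\beta\xi}\leqslant1-\frac{\beta\xi}{1+\varepsilon}.
\]
Therefore $\E(X_Q\mid\mathcal F)\leqslant x_Qe^{\beta a}(1-\beta a)\leqslant x_Q$. By Lemma~\ref{main} some value of $I$ gives a safe vector, and Painter plays it.

So $x$ is safe at all times. The total weight at a vertex is then always less than $1$, and hence fewer than $K_0$ edges through a vertex ever become urgent. Whenever an edge is blocked, an urgent edge meeting it is painted. This happens fewer than $nK_0$ times. An edge is active at most $K-K_0$ times. Thus an unpainted edge never loses all of its $K+nK_0$ tokens.
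\end{proof}

Since $\varepsilon$ is arbitrarily small and $\chi'_P(H)\geqslant\chi'(H)$, Lemma~\ref{strategy} gives both parts of Theorem~\ref{edges}.

\section{Further questions}

\begin{itemize}
\item Theorem~\ref{edges} is only asymptotic. Does every multigraph satisfy $\chi'_P(H)=\chi'(H)$?

\item Can the factor $\ln\ln\Delta$ be removed from Theorem~\ref{Kr}?

\item Our strategies ask Painter to recognize safe vectors. Are there strategies with the same guarantees that run in polynomial time?

\item Lemma~\ref{main} applies when a random answer keeps every local danger from growing on average. We do not see such an answer in Maker--Breaker games. Is there a variant of the lemma that helps with Beck's neighborhood conjecture~\cite{Beck}?
\end{itemize}

\end{document}
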